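\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\varphi}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Competitive adsorption in porous media]{Competitive adsorption in porous media:\\ regularity without a scalar reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study parabolic systems for solutes that compete for the adsorption sites of a porous medium, each with its own affinity. The main result is a De Giorgi--Nash theorem for strongly coupled systems of Temple type with measurable coefficients, in any dimension and with any number of unknowns. It yields everywhere regularity and global classical solutions for the multicomponent Langmuir model, and global smooth solutions for the degenerate size-exclusion system with arbitrary diffusivities. For two species with a Freundlich isotherm we prove uniqueness. In the plane, or for well separated affinities, we also obtain existence, H\"older continuity across the free boundary, finite speed of propagation and instantaneous invasion.
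\end{abstract}
\maketitle

\section{Introduction}

Solutes that travel together through an aquifer or a chromatographic column compete for the same sites on the solid. If adsorption is instantaneous, their concentrations $z=(z_1,\dots,z_N)\ge0$ obey
\begin{equation}\label{model}
\partial_t b(z)=\dive(D\nabla z)-q\cdot\nabla z+f ,
\end{equation}
where $D$ is the dispersion tensor and $q$ the Darcy velocity. With $|z|_1=\sum_i|z_i|$, the Langmuir and Freundlich isotherms give
\begin{align}
b_i(z)&=\Big(\phi+\frac{K_i}{1+|z|_1}\Big)z_i,\tag{L}\label{L}\\
b_i(z)&=\big(\phi+K_i|z|_1^{p-1}\big)z_i,\qquad 0<p<1.\tag{F}\label{F}
\end{align}
Here $\phi\ge0$ is the porosity and $0<K_1\le\dots\le K_N$ are the affinities.

Kuusi, Monsaingeon and Videman \cite{KMV} studied well-posedness, regularity and free boundaries for a class of isotherms that contains \eqref{F} with $K_1=\dots=K_N$. The total density then solves a scalar equation, and their analysis rests on this fact. Ba\'ia, Bozorgnia, Monsaingeon and Videman \cite{BBMV} treated another idealization, in which $b$ is the gradient of a convex function as in \cite{AL}. Real solutes have different affinities. Then no scalar equation splits off and $b$ is not a gradient. This is the case considered here.

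\subsection{Systems of Temple type}
The Langmuir model belongs to the following class. Let $\K\subset\R^N$ be compact and convex with non-empty interior. Let $I_1,\dots,I_N$ be non-degenerate compact intervals with $\max I_j\le\min I_{j+1}$, and put $\Lambda=\bigcup_jI_j$. Given functions $R_j:\K\to I_j$, set
\[
P(\lambda,u)=\prod_{j=1}^N\big(R_j(u)-\lambda\big).
\]
We assume:
\begin{itemize}
\item[$(H_1)$] The map from $u\in\K$ to the $N$ lower coefficients of $P(\cdot,u)$ is smooth and injective, with invertible differential.
\item[$(H_2)$] There is a smooth function $W\ne0$ on $\Lambda\times\K$ such that $V=WP$ is affine in $u$, say $V(\lambda,u)=\ell(\lambda)u+\ell_0(\lambda)$ with a row vector $\ell(\lambda)$.
\end{itemize}
Thus the level sets of the $R_j$ lie in hyperplanes. Neighbouring roots may collide, and they need not be Lipschitz functions of $u$ where they do.

We consider functions $u(x,t)\in\K$, $x\in\R^n$, with $\nabla u\in L^2$, which solve
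\begin{equation}\label{sys}
\partial_tu=\dive(J+F)+f,\qquad |J|\le L|\nabla u|,\quad |F|\le L,\quad|f|\le L(1+|\nabla u|)
\end{equation}
in distributions, with $L\geq1$. Writing $v_\lambda=V(\lambda,u)$, our hypothesis on the flux is:
\begin{itemize}
\item[$(H_3)$] At almost every $(x,t)$ and for all $\lambda\in\Lambda$,
\[
\ell(\lambda)J=a_\lambda\nabla v_\lambda+v_\lambda Z_\lambda .
\]
The matrices $a_\lambda$ and vectors $Z_\lambda$ are measurable in $(x,t)$ and $C^1$ in $\lambda$, with
\[
a_\lambda\xi\cdot\xi\ge L^{-1}|\xi|^2,\qquad|a_\lambda|+|\partial_\lambda a_\lambda|\le L,\qquad|Z_\lambda|+|\partial_\lambda Z_\lambda|\le L|\nabla u|.
\]
\end{itemize}
For example, let $A(u)$ be a smooth matrix with positive eigenvalues which has global coordinates of Riemann invariants with flat level sets, as in Temple's class of conservation laws \cite{Te,Se}. Shift the invariants so that their ranges are disjoint. Then the hypotheses hold for $J_i=D(x,t)\sum_kA_{ik}(u)\nabla u_k$, with any bounded, measurable and uniformly elliptic $D$.

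\subsection{The initial value problems}
Let $\Omega\subset\R^n$ be a bounded, connected, smooth domain. For \eqref{L} we pose \eqref{model} in $\Omega\times(0,\infty)$ with
\begin{equation}\label{bc}
D\nabla z_i\cdot\nu=0\ \text{ on }\partial\Omega,\qquad z(\cdot,0)=z^0 .
\end{equation}
In the same domain, with no flux through the boundary, we consider the size-exclusion system
\begin{equation}\label{SE}
K_i\,\partial_tc_i=\dive(c_0\nabla c_i-c_i\nabla c_0)\quad(1\le i\le N),\qquad c_0=1-\sum_{i=1}^Nc_i .
\end{equation}
It degenerates where $c_0=0$. For \eqref{F} we study the Cauchy problem
\begin{equation}\label{CP}
\partial_tb(z)=\Delta z\ \text{ in }\R^n\times(0,\infty),\qquad z(\cdot,0)=z^0,
\end{equation}
which degenerates where $z=0$. The notions of solution are given in Definition~\ref{def:weak}.

\subsection{Main results}
We write $X=(x,t)$, $Q_r(X)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0)$. In the first three theorems $n$ and $N$ are arbitrary and nothing is assumed to be small.

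\begin{theorem}\label{th:main}
Assume $(H_1)$--$(H_3)$ and let $u$ solve \eqref{sys} in $Q_1$. Then
\[
\|u\|_{C^{\alpha,\alpha/2}(Q_{1/2})}\le C,
\]
where $\alpha=\alpha(n,L)\in(0,1)$ and $C$ depends only on $n$, $L$ and the objects in $(H_1)$--$(H_2)$. The corresponding estimate holds up to a Lipschitz lateral boundary on which $(J+F)\cdot\nu=0$, with constants depending also on the boundary.
\end{theorem}

\begin{theorem}[Langmuir isotherm]\label{th:L}
Let $b$ be given by \eqref{L}.
\begin{enumerate}
\item[(i)] If $D,q,f$ are bounded and measurable and $D$ is uniformly elliptic, then every bounded non-negative weak solution of \eqref{model} is locally H\"older continuous.
\item[(ii)] Let $D(x)=D(x)^T>0$ and $q(x)$ be smooth on $\overline\Omega$, and let $f=0$. For every bounded $z^0\ge0$, problem \eqref{model}, \eqref{bc} has a non-negative weak solution $z\in C^\infty(\overline\Omega\times(0,\infty))$ with
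\begin{equation}\label{rollup}
1+|z|_1\le\frac{K_N}{K_1}\Big(1+\sup_\Omega|z^0|_1\Big).
\end{equation}
If $z^0\in C(\overline\Omega)$, it is the only bounded non-negative weak solution.
\end{enumerate}
\end{theorem}

\begin{theorem}[Size exclusion]\label{th:SE}
Let $c^0_0,\dots,c^0_N\ge0$ be measurable with sum one and $\int_\Omega c_0^0>0$. Then \eqref{SE} has a non-negative weak solution with these data which is smooth on $\overline\Omega\times(0,\infty)$ and satisfies $\inf_{\Omega\times(\tau,\infty)}c_0>0$ for every $\tau>0$. If the data are continuous on $\overline\Omega$ and $\min c_0^0>0$, there is exactly one non-negative weak solution with $\inf c_0>0$ and $\nabla c\in L^2_{\rm loc}(\overline\Omega\times[0,\infty))$.
\end{theorem}

\begin{theorem}[Freundlich isotherm]\label{th:F}
Let $b$ be given by \eqref{F}, with $N=2$ or $p>\frac{\sqrt N-1}{\sqrt N+1}$. Let $z^0\ge0$ and $|z^0|_1\le M$. Then \eqref{CP} has at most one bounded non-negative very weak solution. Assume in addition that
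\begin{equation}\label{cases}
n\le2,\qquad\text{or}\qquad N=2\ \text{ and }\ pK_2>K_1.
\end{equation}
Then this solution exists, and the following holds with $\alpha,C>0$ depending only on $n,p,K_1,\dots,K_N$.
\begin{enumerate}
\item[(i)] $|z|_1\le CM$, $z\in C^{\alpha,\alpha/2}(\R^n\times(\tau,\infty))$ for all $\tau>0$, and $z$ is smooth in $\{z\ne0,\ t>0\}$.
\item[(ii)] $\supp z(\cdot,t)$ lies within distance $C(M^{1-p}t)^{1/2}$ of $\supp z^0$.
\item[(iii)] For $t>0$, $z_i(\cdot,t)$ is positive throughout every connected component of $\{z(\cdot,t)\ne0\}$ that meets $\supp z_i^0$.
\end{enumerate}
\end{theorem}

Some structure is needed in Theorem~\ref{th:main}, since quasilinear parabolic systems can lose regularity even in the plane \cite{Mo}. An entropy structure gives partial regularity, as shown by Braukhoff, Raithel and Zamponi \cite{BRZ}. The size-exclusion system was analyzed by Burger, Di~Francesco, Pietschmann and Schlake \cite{BDPS}, and has global weak solutions \cite{BDPS,ZJ,HB}. As far as we know, its global regularity for distinct diffusivities and large data was open, as was that of the Langmuir model.

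The closest work is Bothe's recent construction of global strong solutions for Maxwell--Stefan diffusion with three species \cite{Bo3}, with additive frictions \cite{BoA}, and in the affine Darken class \cite{BoD}. He uses interlacing roots as coordinates, and a De Giorgi argument with one-sided truncations. Those papers start from regular compatible data and treat particular models in a homogeneous medium. Theorem~\ref{th:main} applies to every weak solution, to the whole Temple class and to measurable coefficients, and its proof extends to the degenerate states of \eqref{SE}. In chromatography the roots $R_j$ are the classical Riemann invariants \cite{RAA}, and $(v_\lambda)_+$ are the usual entropies of a Temple system \cite{Se}.

The proof has two difficulties. First, the level set inequalities for $R_j$ contain a drift of size $|\nabla u|$, which is only known to lie in a critical Morrey space based on $L^2$. In high dimensions this is too little for the usual iteration through the Sobolev inequality; compare \cite{NU}. We replace that inequality by a covering argument and a Poincar\'e inequality that is one-sided in time. An inequality of the latter kind is used for kinetic equations in \cite{GM}. Second, the estimates degenerate where roots collide, which in the models happens when a species is absent. We handle this by treating the roots in increasing order.

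The Freundlich system with distinct affinities is not of Temple type. There we use a scalar product in which $b$ is monotone, and a convex Riemann invariant. Part (iii) of Theorem~\ref{th:F} is the instantaneous invasion predicted at the end of \cite{KMV}. We do not settle Freundlich regularity outside the stated cases, species-dependent exponents, or uniqueness for discontinuous data in Theorems~\ref{th:L} and~\ref{th:SE}.

\subsection{Physical background}
In terms of the physical concentrations $\gamma_i$, the adsorbed amount of species $i$ is $N_ik_i\gamma_i/(1+\sum_jk_j\gamma_j)$ in Langmuir's law; see \cite{BBMV}. The substitution $z_i=k_i\gamma_i$ gives \eqref{L} with $K_i$ proportional to $N_ik_i$, so all capacities $N_i$ and binding constants $k_i$ are covered. A strongly adsorbed species can displace a weaker one and raise its concentration above the initial values. Estimate \eqref{rollup} bounds this overshoot.

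The law of Sheindorf, Rebhun and Sheintuch \cite{SRS} is $C_i\gamma_i(\sum_ja_{ij}\gamma_j)^{p_i-1}$. For $a_{ij}=k_j/k_i$ and a common exponent, the same substitution gives \eqref{F}. Finally, \eqref{SE} describes particles that move by hopping to vacant sites, $c_0$ being the fraction of vacancies. It is a standard model for crowded ion channels.

\subsection{Outline}
Section~\ref{s:apriori} contains the a priori estimates and the proof of Theorem~\ref{th:main}. Section~\ref{s:weak} proves Theorem~\ref{th:L}. Section~\ref{s:FB} treats the two degenerate problems and proves Theorems~\ref{th:SE} and~\ref{th:F}.

\section{A De Giorgi class and a priori estimates}\label{s:apriori}

We begin with three scalar lemmas. Suprema, infima and oscillations are essential ones, and $h_\mu=(h-\mu)_+$.

\begin{definition}
Let $M\ge1$ and $\kappa\in[0,1]$. A function $h\in C([-1,0];L^2(B_1))$ with $0\le h\le1$ belongs to $\G(M,\kappa)$ if there is $\Gamma\ge\max\{1,|\nabla h|\}$ such that
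\begin{equation}\label{morrey}
\iint_{Q_1\cap Q_r(X)}\Gamma^2\le Mr^n\qquad\text{for all }X\in\R^{n+1},\ r>0,
\end{equation}
and
\begin{multline}\label{DG}
\int h_\mu^2\ff^2\Big|_{t_2}+\int_{t_1}^{t_2}\!\!\int|\nabla h_\mu|^2\ff^2\le M\int h_\mu^2\ff^2\Big|_{t_1}\\
+M\int_{t_1}^{t_2}\!\!\int\Big[h_\mu^2\big(|\nabla\ff|^2+|\partial_t\ff|+\Gamma|\nabla\ff|\big)+\kappa\Gamma\ff^2\one_{\{h>\mu\}}\Big]
\end{multline}
for all $\mu\in[0,\frac12]$, $-1\le t_1<t_2\le0$ and smooth $0\le\ff\le1$ vanishing near $\partial B_1$.
\end{definition}

If $Q_r(X)\subset Q_1$ is rescaled to $Q_1$, then $h$ becomes an element of $\G(C(n)M,\kappa r)$, with $1+r\Gamma$ in place of $\Gamma$. In the next three proofs constants depend on $n$ and $M$.

\begin{lemma}[One-sided Poincar\'e inequality]\label{l:P}
Let $h\in\G(M,\kappa)$, $0\le k<\frac12$, $\hat h=\min\{\max\{h,k\},\frac12\}$ and $Q=Q_r(X)\subset Q_1$. Then
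\[
\fint_Q\fint_Q\one_{\{t_1<t_2\}}\big(\hat h(X_2)-\hat h(X_1)\big)_+\,dX_1\,dX_2\le C\Big(r\fint_Q|\nabla h_k|+\kappa r\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
We may assume $Q=Q_1$ and $\eps:=\fint_Q|\nabla h_k|\le1$. Let $\tilde h=\max\{h,k\}$, let $m(t)$ be its mean over $B_1$, and put
\[
\sigma(t)=\int_{B_1}|\tilde h-m(t)|,\qquad\gamma(t)=\|\Gamma(t)\|_{L^2(B_1)} .
\]
Then $\int\sigma\le C\eps$ and $\int\gamma^2\le M$. Fix a non-zero cut-off function $\ff(x)$ and a time $t_1$ with $\mu:=m(t_1)\le\frac12$. Set $Y(t)=\int h_\mu^2\ff^2$. Since $\mu\ge k$, we have $|h_\mu-(m-\mu)_+|\le|\tilde h-m|\le1$. Hence
\[
(m-\mu)_+^2\le C(Y+\sigma),\qquad\int_{B_1}h_\mu^2\Gamma\le C\gamma\,(Y+\sigma^{1/2}),\qquad Y(t_1)\le\sigma(t_1).
\]
Inequality \eqref{DG} and Gronwall's lemma give $Y(t_2)\le C(\sigma(t_1)+\eps^{1/2}+\kappa)$ for $t_2>t_1$. With $\hat m=\min\{m,\frac12\}$ we get
\[
\big(\hat m(t_2)-\hat m(t_1)\big)_+^2\le C\big(\sigma(t_1)+\sigma(t_2)+\eps^{1/2}+\kappa\big).
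\]
This is trivially true if $m(t_1)>\frac12$. Take the square root, integrate in $t_1<t_2$, and use $|\hat h-\hat m|\le|\tilde h-m|$.
\end{proof}

\begin{lemma}\label{l:DG}
There is $\nu=\nu(n,M)>0$ such that every $h\in\G(M,1)$ with $|\{h>0\}|\le\nu$ satisfies $h\le\frac12$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Put $k_i=\frac12-2^{-i-1}$, $r_i=\frac12+2^{-i-1}$, $A_i=Q_{r_i}\cap\{h>k_i\}$ and $Y_i=\iint_{A_i}\Gamma$. Then $Y_0\le(M\nu)^{1/2}$. It suffices to prove
\begin{equation}\label{rec}
Y_{i+1}\le C^{i+1}Y_i^{1+\frac1{2n+1}},
\end{equation}
since this gives $Y_i\to0$ for small $\nu$. Fix $i$ and write $k=k_i$, $\delta=2^{-i-3}$ and $\rho=c\delta^{16}$, with $c\in(0,1)$ chosen below. By \eqref{DG},
\begin{equation}\label{en}
\iint_{Q_{r_i-\delta}}|\nabla h_k|^2\le C\delta^{-2}Y_i .
\end{equation}
If $Y_i\ge\frac34\delta|Q_\rho|$, then \eqref{rec} follows from $Y_{i+1}\le Y_i$. Assume the opposite.

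Let $X=(x,t)\in A_{i+1}$ be a Lebesgue point of $h$. Let $m(r)$ be the mean of $\hat h-k$ over $B_r(x)\times(t-r^2,t-r^2/4)$, with $\hat h$ as in Lemma~\ref{l:P}. Then $m(\rho)\le\delta$ and $m(0^+)\ge2\delta$, while
\[
m(r/2)-m(r)\le C(\eps_r+r)^{1/4},\qquad\eps_r:=r\fint_{Q_r(X)}|\nabla h_k| .
\]
If $\eps_r\le r^{1/4}$ for all $r\le\rho$, summation over $r=2^{-l}\rho$ gives $\delta\le C\rho^{1/16}$. This is false for small $c$. So there is $r=r(X)\le\rho$ with $\eps_r>r^{1/4}$, and then
\[
r^{n+1/2}\le C\iint_{Q_r(X)}|\nabla h_k|^2 .
\]
Cylinders are balls for the metric $\max\{|x|,|2t|^{1/2}\}$. By Vitali's lemma we can select disjoint ones among these, of radii $\rho_l$, whose fivefold dilates cover almost all of $A_{i+1}$. The selected cylinders lie in $Q_{r_i-\delta}$. By \eqref{morrey}, the Cauchy--Schwarz inequality and \eqref{en},
\[
Y_{i+1}\le C\sum_l\rho_l^{n+1}\le C\Big(\sum_l\rho_l^{n+1/2}\Big)^{1+\frac1{2n+1}}\le C\big(\delta^{-2}Y_i\big)^{1+\frac1{2n+1}}.\qedhere
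\]
\end{proof}

\begin{lemma}[Expansion of positivity]\label{l:G}
Given $M\ge1$ and $\tau\in(0,1)$, there are $i_0\in\mathbb N$ and $\kappa\in(0,1]$ with the following property. Let $y\ge0$ in $Q_1$ satisfy
\[
\big|\{y\ge1\}\cap\big(B_1\times(-1,-\tau)\big)\big|\ge\tau,
\]
and let $h^i=\min\{(2-2^iy)_+,1\}$ belong to $\G(M,\kappa)$ for $1\le i\le i_0$. Then $y\ge2^{-i_0}$ in $B_{1/2}\times(-\tau/2,0)$.
\end{lemma}

\begin{proof}
The sets $\{0<h^i<1\}$ are disjoint, so one with $i<i_0$ has measure at most $C/i_0$. Since $|\nabla h^i|\le\Gamma$, for this $i$ we have $\iint|\nabla h^i|\le Ci_0^{-1/2}$. Lemma~\ref{l:P} with $k=0$ and $r=1$ gives
\[
\tau\,\big|\{y\le2^{-i}\}\cap\{t>-\tau\}\big|\le C(i_0^{-1/2}+\kappa)^{1/4}.
\]
Now $\{h^{i+1}>0\}=\{y<2^{-i}\}$. For $i_0$ large and $\kappa$ small, Lemma~\ref{l:DG} therefore applies to $h^{i+1}$ in each $Q_{\sqrt\tau/2}(X)$ with $X\in B_{1/2}\times(-\tau/2,0]$. It yields $y\ge2^{-i-1}$ in $B_{1/2}\times(-\tau/2,0)$.
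\end{proof}

We turn to system \eqref{sys}. Constants may now depend on $n$, $L$ and the objects in $(H_1)$--$(H_2)$. Since $\partial_tu\in L^2(H^{-1})$ and $\K$ is convex, mollification in time shows that $u$ is continuous in time with values in $L^2_{\rm loc}$, and that for every $e\in C^{1,1}(\K)$
\begin{equation}\label{chain}
\partial_te(u)=\dive\big(e'(u)(J+F)\big)-\nabla[e'(u)]:(J+F)+e'(u)f .
\end{equation}
We first construct an entropy that is smooth on all of $\K$. It plays the role of the glued entropy of \cite{BRZ}.

\begin{lemma}\label{l:ent}
There are a smooth function $\eta$ and $c>0$ such that $\eta''\ge c$ on $\K$ and $\eta''(u)\xi:J\ge c|\xi|^2$ whenever $u\in\K$ and $\xi,J\in\R^{N\times n}$ satisfy the relations in $(H_3)$ with $\xi$ in place of $\nabla u$. Consequently, a solution in $Q_{3r}(X)$, $r\le1$, satisfies
\begin{equation}\label{cacc}
\iint_{Q_{2r}(X)}|\nabla u|^2\le Cr^n .
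\end{equation}
\end{lemma}

\begin{proof}
For small $\eps>0$ choose a smooth $\Psi$ with $\one_{[-\eps,\eps]}\le\Psi''\le\one_{[-2\eps,2\eps]}$, and put $\eta(u)=\int_\Lambda\Psi(V(\lambda,u))\,d\lambda$. We claim that
\begin{equation}\label{hess}
\int_\Lambda\Psi''(V)\,|\ell(\lambda)\xi|^2\,d\lambda\ge c\eps^2|\xi|^2\qquad(\xi\in\R^N),
\end{equation}
with $c$ independent of $\eps$.

As $R_{j+2}-R_j\ge|I_{j+1}|$, at most two roots can be close to each other. Let $\tau=c_1\sqrt\eps$. If $R_{j+1}-R_j<\tau$, put $\lambda_j=R_j-\tau$ and $\lambda_{j+1}=R_{j+1}+\tau$. For the remaining indices put $\lambda_j=R_j$. For small $c_1$, the points $\lambda_j\in I_j$ are $\tau$-separated and $|V(\lambda_j,u)|\le C\tau^2\le\eps/2$. Hence there are $\tau/2$-separated intervals $E_j\subset I_j$ of length $c\eps$ on which $|V|\le\eps$.

The polynomial $\dot P=\partial_uP\,\xi$ has degree less than $N$, and norm at least $c|\xi|$ by $(H_1)$. Also $\ell\xi=W\dot P+O(|V||\xi|)$. Lagrange interpolation at points $\mu_j\in E_j$, each of which has at most one close neighbour, gives
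\[
|\xi|\le C\eps^{-1/2}\sum_j|\dot P(\mu_j)|\le C\eps^{-1/2}\Big(\sum_j|\ell(\mu_j)\xi|+\eps|\xi|\Big).
\]
Absorbing the last term, squaring and averaging over $\mu_j\in E_j$ proves \eqref{hess}.

Next, $|V|\ge c\min_j|R_j-\lambda|^2$, so $\{\lambda:|V|\le2\eps\}$ has measure at most $C\sqrt\eps$. By $(H_3)$ and Young's inequality,
\[
\eta''(u)\xi:J\ge\int_\Lambda\Psi''(V)\big(c|\ell\xi|^2-CV^2|\xi|^2\big)\,d\lambda\ge(c\eps^2-C\eps^{5/2})|\xi|^2 .
\]
Fix $\eps$ small. Then \eqref{cacc} follows by testing \eqref{chain} for $e=\eta$ with the square of a cut-off function.
\end{proof}

We now connect the roots with the class $\G$. Fix $j$, a level $k$ and a step $\delta\ne0$ of either sign, such that $\lambda(s)=k+\delta s$ is interior to $I_j$ for $0\le s\le1$. Given a constant $\Pi\ne0$, put
\begin{gather*}
y=\frac{R_j(u)-k}\delta,\qquad h=\min\{y_+,1\},\qquad\tilde\ell_s=\frac{\ell(\lambda(s))}{\Pi\delta},\\
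\tilde v_s=\frac{v_{\lambda(s)}}{\Pi\delta}=w_s\,(y-s),\qquad w_s=\frac{W(\lambda(s),u)}{\Pi}\prod_{i\ne j}\big(R_i(u)-\lambda(s)\big).
\end{gather*}
The sign of $\Pi$ is always chosen so that $w_s>0$. The root $R_j$ is simple where $0\le y\le1$, so $h$ is a Lipschitz function of $u$. The next lemma does not use $(H_3)$ or the value of $L$.

\begin{lemma}\label{l:K}
Let $u$ solve \eqref{sys} in $Q_4$. Suppose that $\Gamma\ge1$ satisfies \eqref{morrey} and that, in $Q_1$ and for $s\in[0,1]$,
\begin{enumerate}
\item[(a)] $y\le M$ and $M^{-1}\le w_s\le M$;
\item[(b)] $\tilde\ell_yJ\cdot\nabla y\ge M^{-1}|\nabla y|^2$ and $|\tilde\ell_yJ|\le M|\nabla y|$ on $\{0<y<1\}$;
\item[(c)] $|\tilde\ell_sJ|+|\partial_s\tilde\ell_sJ|\le\Gamma$ on $\{y>0\}$;
\item[(d)] $|\tilde\ell_sF|\le M\kappa$ and $|\tilde\ell_sf|\le M\kappa\Gamma$, with $\kappa\le1$.
\end{enumerate}
Then $h\in\G(M',\kappa)$ with $M'=M'(n,M)$.
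\end{lemma}

\begin{proof}
By (b) and (c), $|\nabla h|\le M\Gamma$. For $\mu\in[0,\frac12]$ we apply \eqref{chain} to
\[
e=\int_\mu^1(\tilde v_s)_+\,ds,\qquad e'=\int_\mu^{\mu+h_\mu}\tilde\ell_s\,ds .
\]
By (a), $e$ is comparable to $h_\mu^2$. By (b), $\nabla e':J=\tilde\ell_hJ\cdot\nabla h_\mu\ge M^{-1}|\nabla h_\mu|^2$. Moreover
\[
|e'J|\le C\big(h_\mu|\nabla h_\mu|+h_\mu^2\Gamma\big).
\]
Indeed, for $\mu<s<y<1$ we have $|\tilde\ell_sJ|\le M|\nabla y|+(y-s)\Gamma$, while for $y\ge1$ we have $h_\mu\ge\frac12$ and use (c). Finally, (d) gives $|e'F|\le M\kappa h_\mu$, $|\nabla e':F|\le M\kappa|\nabla h_\mu|$ and $|e'f|\le M\kappa\Gamma h_\mu$. Testing with $\ff^2$ and using Young's inequality yields \eqref{DG}.
\end{proof}

\begin{prop}[Reduction of oscillation]\label{p:osc}
For every $\omega\in(0,1)$ there is $\eps\in(0,1)$ with the following property. Let $u$ satisfy \eqref{sys} and $(H_3)$ in $Q_4$, with $|F|\le\eps^3$ and $|f|\le\eps^3(1+|\nabla u|)$. Suppose that $\osc_{Q_4}R_j\ge8\omega$ and, if $j>1$, that $\osc_{Q_4}R_{j-1}\le\eps$. Then
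\[
\osc_{Q_\eps}R_j\le\osc_{Q_4}R_j-\eps .
\]
\end{prop}

\begin{proof}
\noindent{\bf Step 1: Membership in the class.}
Suppose that $\lambda([-1,1])$ is interior to $I_j$, that (a) holds in $Q_4$ for all $|s|\le1$, and that
\[
|\delta|\le\min\{1,|\Pi|\},\qquad\eps^3\le\kappa\delta^2,\qquad\kappa\le1 .
\]
We show that $h\in\G(M',\kappa)$, where $M'$ depends on $M$ but not on $\delta$ or $\Pi$.

At $s=y$, hypothesis $(H_3)$ reads $\tilde\ell_yJ=w_y\,a_{R_j}\nabla y$, which gives (b). Each $\tilde v_s$ solves
\[
\partial_t\tilde v_s=\dive\big(a_{\lambda(s)}\nabla\tilde v_s+\tilde v_sZ_{\lambda(s)}+\tilde\ell_sF\big)+\tilde\ell_sf ,
\]
and $(\tilde v_s)_+\le C$ by (a). Testing with $(\tilde v_s)_+\ff^2$ and using \eqref{cacc}, we find $\iint_{Q_r(X)}|\nabla(\tilde v_s)_+|^2\le Cr^n$ for $X\in\overline{Q_1}$ and $r\le1$. Hence
\[
\Gamma_0^2=1+|\nabla u|^2+\int_{-1}^0|\nabla(\tilde v_s)_+|^2\,ds
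\]
satisfies \eqref{morrey} with a controlled constant.

On $\{y>0\}$ we have $|\tilde v_s|\le C$ for $|s|\le1$, and $\tilde v_s>0$ for $s\le0$. The function $\pi(s)=\tilde v_s/W(\lambda(s),u)$ and its spatial gradient are polynomials in $s$ of degree at most $N$. They satisfy $|\pi|\le C$ and $\int_{-1}^0|\nabla\pi|^2ds\le C\Gamma_0^2$. All norms on such polynomials are equivalent, so
\[
|\partial_s\tilde v_s|\le C,\qquad|\nabla\tilde v_s|+|\partial_s\nabla\tilde v_s|\le C\Gamma_0\qquad(|s|\le1).
\]
Now $(H_3)$ and its derivative in $s$ give (c) with $\Gamma=C\Gamma_0$. Condition (d) holds because $|\Pi\delta|\ge\delta^2$. Lemma~\ref{l:K} applies.

\smallskip\noindent{\bf Step 2: The first alternative.}
Let $m=\inf_{Q_4}R_j$, so that $[m,m+8\omega]\subset I_j$. Take $k=m+2\omega$, $\delta=\omega$ and $|\Pi|=1$. If $\eps\le\omega$, Step 1 applies with $\kappa=1$ and $M=M(\omega)$. By Lemma~\ref{l:DG} there is $\nu=\nu(\omega)$ such that
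\[
|Q_1\cap\{R_j>m+2\omega\}|\le\nu
\]
implies $R_j\le m+3\omega$ in $Q_{1/2}$. The assertion follows in this case.

\smallskip\noindent{\bf Step 3: The second alternative.}
Otherwise $(R_j-m)/\omega$ satisfies the measure hypothesis of Lemma~\ref{l:G} with some $\tau=\tau(\omega)$. Put $\delta_i=2^{-i}\omega$. The function $h^i$ of that lemma corresponds to $k=m+2\delta_i$ and $\delta=-\delta_i$. The levels $\lambda(s)\in[m+\delta_i,m+3\delta_i]$ may be close to $R_{j-1}$, and we compensate by choosing
\[
|\Pi|=m+\delta_i-\sup_{Q_4}R_{j-1}\ge\delta_i\qquad(|\Pi|=1\text{ if }j=1).
\]
If $\eps\le\delta_i$, then $|\Pi|\le\lambda(s)-R_{j-1}\le4|\Pi|$. The roots above $R_j$ are at distance at least $\omega$ from $\lambda(s)$, and those below $R_{j-1}$ at distance at least $|I_{j-1}|$. Also $y\le2$. Thus (a) holds with a constant $M(\omega)$ that is \emph{independent of $i$}.

Let $i_0,\kappa$ be given by Lemma~\ref{l:G} for the resulting $M'$ and for $\tau$. Choose $\eps\le\min\{\kappa,\delta_{i_0},\tau/2\}$. By Step 1, $h^i\in\G(M',\kappa)$ for $i\le i_0$. Hence $R_j\ge m+\delta_{i_0}\ge m+\eps$ in $Q_\eps$.
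\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\noindent{\bf Step 1: Continuity.}
The scaling $u(rx,r^2t)$ preserves $(H_3)$ and multiplies the bounds on $F$ and $f$ by $r$. Fix $\omega$ and the corresponding $\eps$. If $j=1$, or if $R_{j-1}$ has a controlled modulus of continuity, Proposition~\ref{p:osc} is applicable at all sufficiently small scales. After at most $|I_j|/\eps$ applications the oscillation of $R_j$ is below $8\omega$. By induction on $j$ all roots have a controlled modulus of continuity in $Q_{3/4}$. By $(H_1)$, so does $u$.

\smallskip\noindent{\bf Step 2: H\"older continuity.}
Fix $\bar u\in\K$ and put $\lambda_j=R_j(\bar u)$. Let $U_j=v_{\lambda_j}$, except that $U_j=\partial_\lambda v_\lambda|_{\lambda=\lambda_j}$ if $\lambda_j=\lambda_{j-1}$. These affine functions vanish at $\bar u$. They are coordinates on $\R^N$. Indeed, if their linear parts annihilate $\xi$, then $\partial_uP(\cdot,\bar u)\xi$ has $N$ zeros counted with multiplicity, so $\xi=0$ by $(H_1)$.

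Where $|u-\bar u|\le\eps$, hypothesis $(H_3)$ and its derivative in $\lambda$ give
\begin{equation}\label{tri}
\partial_tU_j=\dive(a_{\lambda_j}\nabla U_j+E_j)+f_j,\qquad|E_j|\le C\Big(1+\eps|\nabla u|+\sum_{i<j}|\nabla U_i|\Big),
\end{equation}
with $|f_j|\le C(1+|\nabla u|)$. Let $\Phi_j(r)=r^{-n}\iint_{Q_r(X)}|\nabla U_j|^2$. Compare $U_j$ with the solution of the homogeneous scalar equation that has the same values on the parabolic boundary of $Q_r(X)$. The De Giorgi--Nash theorem \cite{LSU}, with exponent $\alpha_0(n,L)<1$, and the energy estimate for the difference give, for $\vartheta<\frac14$,
\[
\Phi_j(\vartheta r)\le C\vartheta^{2\alpha_0}\Phi_j(r)+C\vartheta^{-n}\Big(\sum_{i<j}\Phi_i(r)+(\eps^2+r^2)\sum_i\Phi_i(r)+r^2\Big).
\]
Let $\alpha=\alpha_0/2$ and $\Phi=\sum_j\beta^j\Phi_j$. Choose successively $\vartheta$, $\beta$, and $\eps,r_0$ small. Then $\Phi(\vartheta r)\le\vartheta^{2\alpha}\Phi(r)+Cr^2$ for $r\le r_0$. With \eqref{cacc} this gives $\Phi(r)\le Cr^{2\alpha}$. The Poincar\'e inequality for solutions of \eqref{sys} and Campanato's criterion yield the H\"older bound. The number $\eps$ depends on $\bar u$, but finitely many balls $B_{\eps(\bar u)/2}(\bar u)$ cover $\K$. By Step 1, the values of $u$ on any cylinder of a fixed small radius lie in one of the doubled balls.

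\smallskip\noindent{\bf Step 3: The boundary.}
If the domain is locally $\{x_n>\psi(x')\}$, apply the volume-preserving map $x\mapsto(x',x_n-\psi(x'))$ and reflect $u$ evenly. By the no-flux condition, the result satisfies \eqref{sys} and $(H_3)$ across the boundary, with a larger $L$.
\end{proof}

\begin{remark}\label{r:pass}
One may append to \eqref{tri} further bounded unknowns $U_j$, $j>N$, which solve uniformly parabolic equations of the same form with $|E_j|\le C|\nabla u|$ and $|f_j|\le C(1+|\nabla u|+|\nabla U_j|)$. The same iteration shows that they are H\"older continuous.
\end{remark}

\section{Weak solutions of the Langmuir system}\label{s:weak}

\begin{definition}\label{def:weak}
A bounded weak solution of \eqref{model} is a bounded distributional solution with $\nabla z\in L^2$ on bounded sets. A weak solution of \eqref{SE} is a bounded distributional solution whose fluxes are square integrable on bounded sets. A bounded very weak solution of \eqref{CP} is a bounded distributional solution. Initial and no-flux conditions are imposed by admitting test functions that do not vanish at $t=0$ or on $\partial\Omega$.
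\end{definition}

Throughout this section $b$ is given by \eqref{L}, and
\[
g=\frac1{1+|z|_1},\qquad u=b(z),\qquad c_0=g,\qquad c_i=gz_i\quad(1\le i\le N).
\]
We consider the slightly more general system
\begin{equation}\label{mob}
\partial_tb(z)=\dive(g^mD\nabla z)-q\cdot\nabla z+f,\qquad m\in\{0,2\}.
\end{equation}
For $m=2$, $D=I$ and $\phi=q=f=0$ it coincides with \eqref{SE} as long as $c_0>0$.

Given $u$, the number $g$ is the unique positive root of $g+\sum_igu_i/(\phi+K_ig)=1$. So $b$ is a diffeomorphism of $\R^N_+$ onto $\R^N_+$ if $\phi>0$, and onto $\{u\ge0:\sum_iu_i/K_i<1\}$ if $\phi=0$. For $0<d<K_1$ its range contains the simplex
\[
\K_d=\Big\{u\ge0:\ \sum_i\frac{u_i}{K_i-d}\le1+\frac\phi d\Big\}.
\]

\begin{lemma}\label{l:L}
Every bounded non-negative weak solution of \eqref{mob} has $u\in\K_d$ for some $d$, and the conclusions of Theorem~\ref{th:main} and Lemma~\ref{l:ent} hold for it.
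\end{lemma}

\begin{proof}
Suppose first that the $K_i$ are distinct. Put $K_0=0$ and
\[
\pi_i(\lambda)=\prod_{0\le k\le N,\ k\ne i}(K_k-\lambda),\qquad P=\sum_{i=0}^Nc_i\pi_i .
\]
The values $P(K_i)=c_i\pi_i(K_i)$ alternate in sign, and $\sum_ic_i=1$. Hence $P=\prod_j(R_j-\lambda)$ with $K_{j-1}\le R_j\le K_j$. These values also determine $c$ linearly, which gives $(H_1)$. From $P(0)=gK_1\cdots K_N$ we get
\begin{equation}\label{gR}
K_1g\le R_1\le K_Ng .
\end{equation}
The identity $(K_i-\lambda)\pi_i=-\lambda\pi_0$ yields $\lambda P=\lambda\pi_0+\sum_{i\ge1}K_ic_i\pi_i$. Therefore
\begin{equation}\label{V}
V:=(\phi+\lambda g)\frac Pg=(\phi+\lambda)\pi_0+\sum_{i\ge1}\pi_iu_i,\qquad\frac Pg=\pi_0+\sum_{i\ge1}\pi_iz_i .
\end{equation}
In particular $\K_d=\{V(d,\cdot)\ge0\}=\{R_1\ge d\}$, and the first assertion follows from \eqref{gR}. We take $I_1=[d,K_1]$ and $I_j=[K_{j-1},K_j]$ for $j>1$. The first identity in \eqref{V} is $(H_2)$, with $\ell=(\pi_1,\dots,\pi_N)$. The second gives
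\[
\ell(\lambda)J=g^mD\,\nabla\frac{v_\lambda}{\phi+\lambda g}\qquad\text{for }J_i=g^mD\nabla z_i,
\]
which is $(H_3)$.

If some $K_i$ coincide, add up the species with equal affinities. The sums $\hat u$ solve the same system with distinct affinities and the same $g$. The flux of $u_i$ is $g^m(\phi+K_ig)^{-1}D\nabla u_i+O(|\nabla\hat u|)$. Hence Remark~\ref{r:pass} applies, and $\eta(\hat u)+\eps|u|^2$ has the properties in Lemma~\ref{l:ent} for small $\eps$.
\end{proof}

For the rest of this section $D,q,f$ are as in Theorem~\ref{th:L}(ii), and we impose \eqref{bc}. The flux is $J_i=D\sum_kA_{ik}(u)\nabla u_k$ with $A=g^mb'(z)^{-1}$, and $\eta''A$ is positive definite.

Let $u$ come from a bounded non-negative weak solution. By Lemma~\ref{l:L} it is H\"older continuous up to $\partial\Omega$ for $t>0$. Near any point $X_0$, the unknown $\eta''(u(X_0))^{1/2}u$ therefore solves a strongly parabolic system in divergence form, with H\"older coefficients and conormal boundary condition. Linear Schauder theory \cite{DZ,LSU} gives first a H\"older continuous gradient, and then $u\in C^\infty(\overline\Omega\times(0,\infty))$. The bounds for $t\ge\tau$ depend on the solution only through $d$. Applied at scale $\sqrt t\le1$, it also gives
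\begin{equation}\label{grad}
\sqrt t\,|\nabla u(x,t)|\le C\osc_{Q_{\sqrt t/2}(x,t)\cap(\Omega\times\R)}u .
\end{equation}

\begin{prop}[Uniqueness]\label{p:un}
If $z^0\in C(\overline\Omega)$, problem \eqref{mob}, \eqref{bc} has at most one bounded non-negative weak solution.
\end{prop}

\begin{proof}
Fix $x_0\in\overline\Omega$ and $t_0\le1$. Put $u^0=b(z^0)$, $\bar u=u^0(x_0)$ and $\ff=\exp(-|x-x_0|/\sqrt{t_0})$. Apply \eqref{chain} to $\eta(u)-\eta(\bar u)-\eta'(\bar u)(u-\bar u)$, which is comparable to $|u-\bar u|^2$. Gronwall's lemma gives
\[
\int_\Omega|u(t_0)-\bar u|^2\ff^2\le C\int_\Omega|u^0-\bar u|^2\ff^2=o(t_0^{n/2})\qquad(t_0\to0),
\]
uniformly in $x_0$. Since $|\nabla u(t_0)|\le Ct_0^{-1/2}$, it follows that $u(t)\to u^0$ uniformly. Then \eqref{grad} gives $\|\nabla u(t)\|_\infty=o(t^{-1/2})$.

Let $\tilde u$ be a second solution and $w=u-\tilde u$. On $(0,T)$ put
\[
I=\int_0^T\|w(t)\|_2^2\,\frac{dt}t,\qquad H=\|w\|^2_{L^2(H^1)}+\|\partial_tw\|^2_{L^2((H^1)')}<\infty .
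\]
As $w(0)=0$, Hardy's inequality gives $I\le\|w\|_{L^2(H^1)}\|w/t\|_{L^2((H^1)')}\le H$. Test the equation for $w$ with $S(x)w$, where $S$ is a smooth symmetric matrix close to $\eta''(u^0)$. For small $T$ the matrix $SA(\tilde u)$ is uniformly positive definite. Using the equation once more to bound $\partial_tw$, we obtain
\[
H\le C\int_0^T\!\!\int_\Omega(1+|\nabla u|^2)|w|^2\le o(1)\,I\qquad(T\to0).
\]
Hence $w=0$ for a short time. The argument can be restarted at any time at which the solutions agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:L}]
Part (i) is in Lemma~\ref{l:L}, and uniqueness is Proposition~\ref{p:un}. We prove existence for \eqref{mob} with either value of $m$.

Let $z^0$ first be smooth and positive. The spectrum of $A$ lies in the open right half-plane. By Amann's theorem \cite{Am} there is a maximal solution, continuous on $\overline\Omega\times[0,T)$ and smooth for $t>0$. Take $0<d<K_1\min g(\cdot,0)$. The functions $y=z_i$ and $y=1-d\sum_iz_i/(K_i-d)$ are initially positive by \eqref{gR}. By \eqref{V} they solve
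\[
\partial_t\big((\phi+\lambda g)y\big)=\dive(g^mD\nabla y)-q\cdot\nabla y,\qquad D\nabla y\cdot\nu=0,
\]
with $\lambda=K_i$ and $\lambda=d$ respectively. By the scalar maximum principle they stay positive. Thus $u\in\K_d$ and $g\ge d/K_N$. Letting $d$ increase gives \eqref{rollup}. The bounds for higher derivatives obtained above show that $T=\infty$.

A general datum is the almost everywhere limit of smooth positive data with $\sup|z^{0,k}|_1\le\sup|z^0|_1+1/k$. The solutions are bounded in every $C^l(\overline\Omega\times[\tau,\infty))$. By \eqref{chain} with $e=\eta$ they are also bounded in $L^2(0,T;H^1(\Omega))$. A subsequence converges to the required solution.
\end{proof}

\section{Degeneracy and free boundaries}\label{s:FB}

The two degenerate problems behave in opposite ways. A saturated region of \eqref{SE} disappears at once, whereas a clean region of \eqref{CP} survives for a positive time.

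\subsection{Size exclusion}
\begin{proof}[Proof of Theorem~\ref{th:SE}]
The last assertion was proved in Section~\ref{s:weak}. For the first, approximate the datum almost everywhere by smooth data with $c_0^0,\dots,c_N^0>0$. Section~\ref{s:weak} provides global positive solutions. We bound $c_0$ from below for $t\ge\tau$, uniformly in the approximation. For this purpose we may assume that the $K_i$ are distinct. Near $\partial\Omega$ we flatten and reflect as before.

\smallskip\noindent{\bf Step 1: The flux.}
Write $\partial_tc_i=\dive J_i$ and $\mathcal H=\sum_{i=0}^Nc_i\log c_i$. Then
\[
\partial_t\mathcal H=\dive\sum_{i\ge1}J_i\log\frac{c_i}{c_0}-\sum_{i\ge1}\frac{K_i|J_i|^2}{c_0c_i}.
\]
Both $\mathcal H$ and $\sqrt{c_0c_i}\log(c_i/c_0)$ are bounded. Hence $J$ is bounded in $L^2(\Omega\times(0,\infty))$, and $\iint_{Q_r}|J|^2\le Cr^n$ whenever the solution is defined in the doubled cylinder.

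\smallskip\noindent{\bf Step 2: The lowest root.}
The polynomial $P$ of Lemma~\ref{l:L} is affine in $c$. So $(H_1)$ and $(H_2)$ hold on the whole simplex of volume fractions, with $W=1$, $I_1=[0,K_1]$ and $\ell_i=\pi_i-\pi_0$. Since $\lambda\ell_i=K_i\pi_i$,
\[
\lambda\,\ell(\lambda)J=c_0\nabla v_\lambda-v_\lambda\nabla c_0 .
\]
Let $R=R_1$. On $\{R<K_1/2\}$ this gives $\ell(R)J=a\nabla R$, where $a=\frac{c_0}R\prod_{i>1}(R_i-R)$ lies between two positive constants by \eqref{gR}. Thus, for $0<\delta\le K_1/4$,
\[
|\ell(\lambda)J|\le C\big(|\nabla R|+\delta|J|\big)\qquad\text{on }\{R<2\delta\},\quad0\le\lambda\le2\delta .
\]
Apply \eqref{chain} to $e=\int_0^{2\delta}(-v_\lambda)_+\,d\lambda\le C\delta^2$. Its flux is at most $C\delta(|\nabla R|+\delta|J|)$ and vanishes outside $\{R<2\delta\}$. Its dissipation on that set is at least $c|\nabla R|^2$. With Step 1 we get $\iint_{Q_r\cap\{R<2\delta\}}|\nabla R|^2\le C\delta^2r^n$.

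After rescaling any cylinder on which the solution is defined to $Q_4$, we can therefore apply Lemma~\ref{l:K} with level $2\delta$, step $-\delta$, $\Pi=1$, $\kappa=0$ and
\[
\Gamma=C\big(1+|J|+\delta^{-1}|\nabla R|\one_{\{R<2\delta\}}\big).
\]
So $\min\{(2-R/\delta)_+,1\}\in\G(M,0)$, with $M$ independent of $\delta$ and of the solution.

\smallskip\noindent{\bf Step 3: Conclusion.}
Cover $\overline\Omega$ by relatively open sets $O_l$ that correspond to balls of radius $r/2$ in the local charts. We can arrange that any two are joined by a chain of exactly $k\le C/r$ overlapping sets, repetitions allowed. Fix $r$ so small that $(k+17)r^2<\tau$.

By Step 2, Lemma~\ref{l:G} applies to $R/\omega$ for every $\omega\le K_1/2$. Hence for each $\gamma>0$ there is $\gamma'\in(0,\frac12)$ with this property: if $R\ge\omega$ on a subset of $O_l\times(t-r^2,t-r^2/2)$ of measure $\gamma$, and $t>16r^2$, then $R\ge\gamma'\omega$ in $O_l\times(t-\gamma'r^2,t]$. The integral $\int_\Omega c_0$ is conserved. So for every $t$ the hypothesis holds for some $l$, with fixed $\omega$ and $\gamma$. The conclusion supplies the hypothesis for each overlapping set at time $t+r^2/2$. After $k$ steps we obtain a uniform positive lower bound for $R$, and hence for $c_0$, on $\Omega\times(\tau,\infty)$.

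By Section~\ref{s:weak}, all derivatives of the approximations are now uniformly bounded for $t\ge2\tau$. With the $L^2$ bound on $J$ we can pass to the limit.
\end{proof}

\subsection{The Freundlich isotherm}
From now on $s=|z|_1$, $\theta=1-p$ and $K=\operatorname{diag}(K_i)$. We assume that $N=2$ or $p>(\sqrt N-1)/(\sqrt N+1)$. To have a family that is closed under changes of amplitude, we consider
\[
b^\sigma(z)=\sigma_1z+(1-\sigma_1)(1-\sigma_2+\sigma_2s)^{-\theta}Kz,\qquad\sigma\in[0,1]^2,
\]
with the restriction $\sigma_2=1$ when $N=2$. For $\mu>0$, the isotherm \eqref{F} satisfies $b(\mu z)=\mu\Theta b^\sigma(z)$ for some $\sigma$ and $\Theta>0$, and $\Theta$ can be absorbed in the time variable. The same is true of each $b^\sigma$ and, for $N\ne2$, of \eqref{F} with $s$ replaced by $s+\eps$. We have
\[
(b^\sigma)'=\sigma_1I+(1-\sigma_1)(1-\sigma_2+\sigma_2s)^{-\theta}B(\chi),\qquad B(\chi)\xi=K\Big(\xi-\theta\chi\sum_i\xi_i\Big),
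\]
where $\chi=\sigma_2z/(1-\sigma_2+\sigma_2s)$. On $\Sigma=\{z\ge0:s\le1\}$ the maps $b^\sigma$ are uniformly $p$-H\"older, and $cs\le|b^\sigma(z)|_1\le Cs^p$.

\begin{lemma}[Monotonicity]\label{l:mon}
There are a constant symmetric matrix $S>0$ and $c>0$ such that $S\xi\cdot(b^\sigma)'(z)\xi\ge c|\xi|^2$ for all $\sigma$, all $z\in\Sigma\setminus\{0\}$ and all $\xi\in\R^N$.
\end{lemma}

\begin{proof}
It suffices to treat $B(\chi)$. Put $\bar\xi=\sum_i\xi_i$. For $N\ne2$ take $S=K^{-1}$. Since $\chi\ge0$ and $|\chi|_1\le1$,
\[
S\xi\cdot B\xi=|\xi|^2-\theta(\chi\cdot\xi)\bar\xi\ge\Big(1-\theta\,\frac{1+\sqrt N}2\Big)|\xi|^2,
\]
and the constant is positive. For $N=2$ we have $\chi_1+\chi_2=1$, and we take
\[
S=\begin{pmatrix}K_2/K_1&1\\1&p+K_1/K_2\end{pmatrix}.
\]
Then $KS\xi=(K_2\xi_1+K_1\xi_2)(1,1)+(0,pK_2\xi_2)$, so
\[
S\xi\cdot B\xi=pK_2\Big[\bar\xi^2-\Big(\theta\chi_2+1-\frac{K_1}{K_2}\Big)\bar\xi\,\xi_2+\xi_2^2\Big].
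\]
The middle coefficient lies in $[0,1+\theta]$, and $1+\theta<2$.
\end{proof}

Let $\Sol$ be the set of smooth, componentwise positive solutions $z:\overline{Q_1}\cap\{t>-1\}\to\Sigma$ of $\partial_tb^\sigma(z)=\Delta z$, with any admissible $\sigma$. Test with $S(b^\sigma(z)-b^\sigma(\bar z))\ff^2$, where $\bar z\in\Sigma$ is constant, and with $S\partial_tz\,\ff^2$. The first estimate bounds $\iint|\nabla z|^2$, and the second then gives
\begin{equation}\label{H1}
\sup_{-r^2/16<t<0}\int_{B_{r/4}}|\nabla z|^2+\iint_{Q_{r/4}}|\partial_tz|^2\le Cr^{n-2}\fint_{Q_r}|b^\sigma(z)-b^\sigma(\bar z)|^2 .
\end{equation}
In particular $\Sol$ is bounded in $H^1(Q_{1/4})$ and precompact in $L^2(Q_{1/4})$. Denote by $z_{X,r}$ the mean of $z$ over $Q_r(X)$, and put $E(X,r)^2=\fint_{Q_r(X)}|z-z_{X,r}|^2$. Oscillations are measured in $|\cdot|_1$.

\begin{lemma}\label{l:eps}
For every $\delta>0$ there are $\eps,C>0$ such that the following holds for $z\in\Sol$ and $Q_r(X)\subset Q_1$.
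\begin{enumerate}
\item[(i)] If $|z_{X,r}|_1\ge\delta$ and $E(X,r)\le\eps$, then in $Q_{r/2}(X)$ we have $|z-z_{X,r}|_1\le\delta$ and $[z]_{C^{1/2,1/4}}\le Cr^{-1/2}$.
\item[(ii)] If $E\le\eps$ on every cylinder contained in $Q_r$, then $\osc_{Q_{r/2}}z\le6\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We claim that there are $\vartheta,\eps_0$ such that $|z_{0,1}|_1\ge\delta/2$ and $E(0,1)\le\eps_0$ imply $E(0,\vartheta)\le\vartheta^{1/2}E(0,1)$. For $z,\bar z\in\Sigma$ with $|\bar z|_1\ge\delta/2$,
\[
|b^\sigma(z)-b^\sigma(\bar z)-(b^\sigma)'(\bar z)(z-\bar z)|\le C_\delta|z-\bar z|^2 .
\]
Take a sequence of such solutions with $E(0,1)\to0$. By \eqref{H1}, a subsequence of $(z-z_{0,1})/E(0,1)$ converges in $L^2(Q_{1/4})$ to a solution of $(b^\sigma)'(\bar z)\partial_tw=\Delta w$. This system has constant coefficients and is strongly parabolic for the scalar product $S$. So the excess of $w$ on $Q_\vartheta$ is at most $C_\delta\vartheta$. The claim follows by contradiction if $C_\delta\vartheta<\vartheta^{1/2}$.

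Iterate the claim at each point of $Q_{r/2}(X)$. The means move by at most $C\eps$ in total, so the iteration continues for small $\eps$. Campanato's criterion gives (i).

(ii) If $|z_{0,r}|_1\ge\delta$, use (i). Otherwise, for small $\eps$, we have $|z_{X,r/2}|_1<2\delta$ for all $X\in Q_{r/2}$. If $|z(X)|_1>3\delta$, then by continuity $|z_{X,\rho}|_1=2\delta$ for some $\rho<r/2$. This contradicts (i). Hence $s\le3\delta$ in $Q_{r/2}$.
\end{proof}

For $N=2$ and $K_1<K_2$ we also need the Riemann invariants. Write $\zeta=z_2/s\in(0,1)$. The characteristic polynomial of $B$ is positive at $0$ and $K_2$ and negative at $K_1$. So its roots satisfy $0<\lambda_-<K_1<\lambda_+<K_2$. Their product is $pK_1K_2$ and their sum has negative derivative in $\zeta$. Hence $\lambda_+'<0<\lambda_-'$.

The left eigenvector for $\lambda=\lambda_\pm$ is $l=(1/(K_i-\lambda))_i$, and the eigenvalue equation says $l\cdot z=ps/(\theta\lambda)>0$. With $e_\pm=(K_2-\lambda_\pm)/(K_2-K_1)$ we have $l\cdot z=s(l_2-l_1)(\zeta-e_\pm)$. Therefore $0<e_+<\zeta<1<e_-$. Define
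\[
R_\pm=sG_\pm(\zeta),\qquad G_\pm>0,\qquad\frac{G_\pm'}{G_\pm}=\frac1{\zeta-e_\pm},\qquad\text{so that}\quad G_\pm''=\frac{e_\pm'\,G_\pm}{(\zeta-e_\pm)^2}.
\]
Thus $G_-''<0<G_+''$. The gradient $\nabla_zR_\pm=G'_\pm\,(-e_\pm,1-e_\pm)$ is parallel to $l$, so solutions satisfy
\begin{equation}\label{RI}
\big(\sigma_1+(1-\sigma_1)\lambda_\pm s^{-\theta}\big)\partial_tR_\pm-\Delta R_\pm=-s\,G_\pm''(\zeta)\,|\nabla\zeta|^2 .
\end{equation}
We normalize $G_-(0)=1$, so that $R_-\le s$. If $pK_2>K_1$, then $\lambda_+(1)=pK_2$ is simple and $e_+(1)<1$. In that case $G_+$ is smooth with $G_+''>0$ on $(0,1]$, and we normalize $G_+(1)=1$. Then $G_+(\zeta)\le\zeta$. So $R_+\le z_2$ is continuous on $\Sigma$ and vanishes exactly where $z_2=0$.

\begin{prop}[H\"older estimate]\label{p:F}
If \eqref{cases} holds, then $\omega(r):=\sup_{z\in\Sol}\osc_{Q_r}z$ satisfies $\omega(r)\le Cr^\alpha$ for some $\alpha>0$.
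\end{prop}

\begin{proof}
In Steps 1 and 2 we show that $\omega(0^+)=0$. Suppose that $\omega(0^+)>6\delta>0$, and choose $z^k\in\Sol$ with oscillation above $6\delta$ on $Q_{k^{-k-1}}$. We pass to subsequences freely, and assume that the parameters converge to some $\sigma$. We will rescale $z^k$ by a radius $r_k\ge k^{-k}$. The rescaled solutions, still called $z^k$, satisfy
\begin{equation}\label{contra}
\osc_{Q_{1/k}}z^k>6\delta
\end{equation}
and converge in $L^2(Q_{1/4})$ to a solution $z\in H^1(Q_{1/4})$.

\smallskip\noindent{\bf Step 1: The plane.}
The case $n=1$ is contained in $n=2$. For $n=2$ the integral $\iint|\partial_tz^k|^2$ is scale invariant, and bounded on $Q_{1/4}$. By the pigeonhole principle we can choose $r_k$ so that, after rescaling, its part over $Q_1\setminus Q_{1/k}$ is at most $C/k$. Then $z$ is independent of time, hence harmonic, and $\osc_{Q_\rho}z\le C\rho$.

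For large $k$ and a suitable $\bar z$, the right side of \eqref{H1} for $z^k$ at $r=\rho$ is therefore at most $C\rho^{2p}$. As $n=2$, Poincar\'e's inequality gives $E\le C\rho^p$ on every cylinder contained in $Q_{\rho/4}$. For small $\rho$, Lemma~\ref{l:eps}(ii) contradicts \eqref{contra}.

\smallskip\noindent{\bf Step 2: Two species with $pK_2>K_1$.}
By the pigeonhole principle choose $r_k$ so that, after rescaling,
\[
m_k:=\sup_{Q_1}R_+(z^k)\le\sup_{Q_{1/k}}R_+(z^k)+\frac1k,
\]
and let $m_k\to m$.

Suppose that $m>0$. Let $T$ be smooth, concave and non-decreasing, with $T(y)=y$ near $0$ and $T$ constant on $[m/2,\infty)$. By \eqref{RI}, $w_k=T(m_k-R_+(z^k))\ge0$ satisfies $\mu_k\partial_tw_k\ge\Delta w_k$. We can take $\mu_k$ between two fixed positive constants, since $s\ge m/4$ wherever $T'\ne0$ and $k$ is large. The weak Harnack inequality of Krylov and Safonov \cite[Chapter VII]{Li} states that, for each small $\tau>0$ and some $\gamma>0$,
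\[
\|w_k\|_{L^\gamma(B_{1/4}\times(-1/16,-\tau))}\le C\inf_{B_{1/4}\times(-\tau/2,0)}w_k .
\]
The right side tends to zero. So $R_+(z)=m$ in $Q_{1/4}$, and $z_2\ge m$ there. On this range $b^\sigma$ and $R_+$ are smooth. Hence $\Delta z\in L^2$, and \eqref{RI} holds for $z$ almost everywhere. It gives $\nabla\zeta=0$, so $\nabla z=0$, and $z$ is a non-zero constant. Lemma~\ref{l:eps}(i) now contradicts \eqref{contra}.

Suppose that $m=0$. Then $z_2^k\to0$ uniformly in $Q_1$. Every limit of the $z^k$, rescaled from arbitrary subcylinders of $Q_1$, has the form $(y,0)$, where $0\le y\le1$ is a weak solution of
\[
\partial_t\big(\sigma_1y+(1-\sigma_1)K_1y^p\big)=\Delta y .
\]
Such solutions have a common interior modulus of continuity \cite{DB}. Arguing by contradiction, we find for each $\eps$ a number $\vartheta$ such that, for large $k$, $E(X,\vartheta\rho)\le\eps$ whenever $Q_\rho(X)\subset Q_1$. Lemma~\ref{l:eps}(ii) in $Q_{\vartheta/2}$ again contradicts \eqref{contra}.

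\smallskip\noindent{\bf Step 3: Intrinsic scaling.}
Take $r_0$ with $\omega(r_0)$ small. For $z\in\Sol$, either Lemma~\ref{l:eps}(i) applies in $Q_{r_0}$ with $\delta=\frac14$, or $s\le\frac12$ in $Q_{r_0}$. In the second case $2z(r_0x/2,\Theta r_0^2t/4)$ belongs to $\Sol$ for some $\Theta\in[1,2]$. Hence
\[
\omega(r)\le\max\big\{Cr^{1/2},\tfrac12\,\omega(2r/r_0)\big\}\qquad(r\le r_0/2),
\]
and iteration finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:F}]
\noindent{\bf Step 1: Uniqueness.}
We use the $H^{-1}$ method for the porous medium equation \cite{Va}, in the scalar product $S$. For two solutions put $U=\int_0^t(z-\tilde z)$. Then $\Delta U=b(z)-b(\tilde z)$, so $U$, $\partial_tU$, $\Delta U$ and $\nabla U$ are bounded on finite time intervals. Lemma~\ref{l:mon} gives $S\partial_tU\cdot\Delta U\ge c|\partial_tU|^2$. With $\ff=e^{-|x|}$, integration by parts yields
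\[
c\int_0^t\!\!\int|\partial_tU|^2\ff+\frac12\int S\nabla U(t):\nabla U(t)\,\ff\le C\int_0^t\!\!\int|\partial_tU||\nabla U|\ff .
\]
By Young's inequality and Gronwall's lemma, $\nabla U=0$ and $\partial_tU=0$.

\smallskip\noindent{\bf Step 2: Existence and (i).}
Approximate $z^0$ almost everywhere by smooth, positive, periodic data with $|z^{0,k}|_1\le2M$. If $N\ne2$, also replace $s$ by $s+1/k$ in \eqref{F}. There is a local classical solution, which is positive by the scalar maximum principle. If $N=2$, then $s$ stays away from zero by the minimum principle, applied to $R_-$ through \eqref{RI}, or to $s$ if $K_1=K_2$.

Let $\mu$ be the maximum of $s$ up to a given time, and suppose that it is attained at $(x_0,t_0)$ with $t_0>0$. Divide by $\mu$ and rescale so that this point becomes the origin and the initial time becomes $-1$. The result lies in $\Sol$. Put $w=|b^\sigma(z)|_1$ and $\ff=\exp(-\sqrt{1+|x|^2})$. Since $s(0,0)=1$, Proposition~\ref{p:F} gives $\int w(\cdot,0)\ff\ge c$. On the other hand
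\[
\frac d{dt}\int w\ff=\int s\Delta\ff\le C\int w\ff,\qquad\int w(\cdot,-1)\ff\le C(M/\mu)^p .
\]
Hence $\mu\le CM$. Proposition~\ref{p:F} now gives H\"older bounds for $t\ge\tau$ that do not depend on $k$. By Schauder theory, as in Section~\ref{s:weak}, the approximations are global, and uniformly smooth where $s$ and $t$ are bounded below. A subsequence converges locally uniformly for $t>0$ to a solution satisfying (i).

\smallskip\noindent{\bf Step 3: Finite speed.}
Suppose that $z^0=0$ in $B_\rho(x_0)$, and let $U=\int_0^ts$. In this ball $\Delta U=|b(z)|_1\ge K_1(\partial_tU)^p$. For small $A=A(n,p,K_1)>0$, the function
\[
\overline U=A|x-x_0|^{2/\theta}(T-t)^{-p/\theta}
\]
satisfies $\Delta\overline U\le K_1(\partial_t\overline U)^p$. If $T=c\rho^2M^{-\theta}$ with $c$ small, then $U\le CMT\le\overline U$ on $\partial B_\rho(x_0)\times[0,T)$.

Suppose that $U-\overline U-\eps t$ has a positive maximum over $\overline B_\rho(x_0)\times[0,T']$, with $T'<T$. There $\partial_tU>\partial_t\overline U$. So the continuous function $\Delta(U-\overline U)$ is positive near an interior spatial maximum, which is impossible. Hence $U(x_0,t)=0$ for $t<T$. This proves (ii).

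\smallskip\noindent{\bf Step 4: Invasion.}
The function $\ff=(\rho^2-|x-x_0|^2)_+^3$ satisfies $\Delta\ff\ge-C_\rho\ff$, and $z_i\le CM^\theta b_i(z)$. Therefore
\[
\int b_i(z(\cdot,t))\,\ff\ge e^{-C't}\int b_i(z^0)\,\ff
\]
with $C'$ depending also on $\rho$ and $M$. It follows that $\supp z_i^0\subset\supp z_i(\cdot,t)$. Thus $z_i(\cdot,t)$ is positive somewhere in each component of $\{s(\cdot,t)>0\}$ that meets $\supp z_i^0$.

In $\{s>0\}$, the function $z_i$ solves a linear parabolic equation with smooth coefficients. By the strong maximum principle, the zero set of $z_i(\cdot,t)$ in such a component is open. It is also relatively closed, so it is empty. This proves (iii).
\end{proof}

\begin{remark}
Step 4 uses only that $z$ is bounded and continuous, and smooth where $s>0$. So (iii) also holds for equal affinities in every dimension, which is the setting in which invasion was predicted in \cite{KMV}.
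\end{remark}

\end{document}
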